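# Computing the Euler genus of a graph in $2^{O(g)}+O(n+m)$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes the Euler genus $g$ and the non-orientable genus of a graph with $n$ vertices and $m$ edges in $2^{O(g)}+O(n+m)$ time. In the algorithms of Mohar and of Kawarabayashi, Mohar, and Reed, the input size is multiplied by a factor at least exponential in $g$.

The algorithm has two independent parts. The first runs in linear time, with constants independent of $g$, and shrinks the graph to $O(g)$ edges without changing either genus. The second computes the Euler, orientable, and non-orientable genus of any graph with $m$ edges in $2^{O(m)}$ time.

## 1 Introduction

### 1.1 Graph genus

Let $G$ be an undirected graph, and write $n$ and $m$ for its numbers of vertices and edges. A sphere with $h$ handles has *Euler genus* $2h$, and a sphere with $k$ crosscaps has Euler genus $k$. The Euler genus $g=\mathrm{eg}(G)$ of $G$ is the least Euler genus of a surface in which $G$ embeds. Its *orientable genus* is the least sufficient number of handles, and its *non-orientable genus* is the least sufficient number $k\ge1$ of crosscaps.

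Thomassen [20, 21] proved that these parameters are NP-hard to compute. Filotti, Miller, and Reif [6] proposed an $n^{O(g)}$ time algorithm, in which Myrvold and Kocay [17] later found an error. The graph minor theory of Robertson and Seymour [18] gives cubic time for each fixed surface, and Mohar [15] achieved linear time. Kawarabayashi, Mohar, and Reed [12] gave a shorter linear-time algorithm. Kociumaka and Pilipczuk [13] obtained $2^{O((t+g)\log(t+g))}n$ time when a tree decomposition of width $t$ is given.

Kawarabayashi *et al.* describe their dependence on $g$ as singly exponential, and their bound has been quoted both as $2^{\mathrm{poly}(g)}n$ and as $2^{O(g)}n$. We know of no proof of the second form. It would imply a $2^{O(m)}$ time algorithm for every graph, whereas enumerating embeddings can take $2^{\Theta(m\log m)}$ time.

### 1.2 Shrinking the input

Arnborg *et al.* [1] recognize many classes of bounded treewidth by repeatedly replacing a small subgraph with a smaller equivalent one. Bodlaender *et al.* [2] and Fomin *et al.* [7] use such replacements to obtain linear kernels for optimization problems on a fixed surface. Their constants depend on the surface, so their results do not give a linear kernel when the genus is the parameter.

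For large treewidth, the standard tool is that an edge enclosed by many nested cycles in a planar part of the graph does not affect the genus; see Thomassen [22]. In their study of excluded minors, Houdaigoui and Kawarabayashi [11] lowered the number of nested cycles to $O(\log g)$.

### 1.3 Our results

We compute the Euler genus and the non-orientable genus deterministically in $2^{O(g)}+O(n+m)$ time (Theorem 5.4). For these two parameters, this improves on either reading of the bound in [12]. The hidden constants are very large.

We first reduce $G$ to $O(g)$ edges using one finite list of local replacements that is valid for all $g$. Two facts make this possible. The first is that connected planar pieces with a bounded boundary fall into finitely many equivalence classes, even when the rest of the graph has unbounded genus. The second is that $O(\log b)$ nested cycles make an edge irrelevant in a planar piece with $b$ boundary vertices, again regardless of the genus. This is a local counterpart of the logarithmic bound in [11].

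We then solve the reduced instance by tracing its faces with a dynamic program over subsets. A signed sum cancels the collections of faces that do not form a surface. This step also computes the orientable genus in $2^{O(m)}$ time.

We do not obtain a $2^{O(g)}$ bound for the orientable genus. No reduction to $O(\mathrm{eg}(G))$ edges can preserve it, because projective-planar graphs have unbounded orientable genus [5].

Section 2 fixes notation, and Section 3 gives the exact algorithm. Section 4 identifies pieces that can be replaced. Section 5 shows that they are abundant and completes the algorithm.

## 2 Preliminaries

See Mohar and Thomassen [16] for background. Graphs may have parallel edges. Loops and isolated vertices do not affect the genus and are discarded.

We describe embeddings by flags, following Lins [14]. An edge $e=uv$ has four *flags* $(e,u,i)$ and $(e,v,i)$, with $i\in\{0,1\}$. They are paired into two *ends*, such as $\{(e,u,0),(e,u,1)\}$, and into two *sides* $\{(e,u,i),(e,v,i)\}$.

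A *scheme* $R$ of $G$ is a third perfect matching of the flags, whose pairs are called *corners*. Each corner joins two flags at the same vertex, and the ends and corners at each vertex must form a single alternating cycle. The *faces* of $R$ are the alternating cycles of sides and corners. The scheme is *orientable* if the graph on the flags formed by all ends, sides, and corners is bipartite.

If $R$ has $f$ faces and $G$ has $c$ components, set
$$\chi(R)=n-m+f,\qquad \mathrm{eg}(R)=2c-\chi(R).$$
A scheme thickens $G$ into a *ribbon surface* of Euler genus $\mathrm{eg}(R)$, with one boundary circle per face. For a subgraph $H$, we write $R|H$ for the scheme obtained by deleting all other edges from this embedding.

To treat both parameters together, fix $\alpha\in\{0,1\}$. The *cost* $\kappa(R)$ is $\mathrm{eg}(R)+\alpha$ if $R$ is orientable, and $\mathrm{eg}(R)$ otherwise. Let $\kappa(G)$ be the least cost of a scheme, and call a scheme of that cost *optimal*. Then $\kappa(G)$ is the Euler genus for $\alpha=0$ and the non-orientable genus for $\alpha=1$. In both cases $\mathrm{eg}(G)\le\kappa(G)\le\mathrm{eg}(G)+1$.

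We use two standard facts.

- **(F1)** Restricting a scheme increases neither its Euler genus nor its cost. If $H_1,\dots,H_k$ are vertex-disjoint subgraphs, then $\sum_i\mathrm{eg}(R|H_i)\le\mathrm{eg}(R)$.
- **(F2)** One can add an edge, identify two vertices, or glue two disjoint boundary arcs of a surface while increasing the Euler genus by at most $2$.

We also use three published results.

- **Grids [19].** A planar graph with no $k\times k$ grid minor has treewidth $O(k)$.
- **Planarization [3, 4].** An $n$-vertex graph of Euler genus $g$ can be made planar by deleting $O(\sqrt{gn})$ vertices.
- **Divisions [8].** For every $r$, the edges of a simple planar graph with $m$ edges can be partitioned into regions of at most $r$ edges, so that the number of vertices a region shares with other regions, summed over all regions, is $O(m/\sqrt r)$.

### 2.1 Pieces and patches

A *piece* is a graph $P$ with a set of labelled *boundary* vertices. A *context* is a graph $H$ that shares no edge with $P$ and no vertex other than boundary vertices. Pieces $P$ and $P'$ with the same boundary are *equivalent* if $\kappa(H\cup P)=\kappa(H\cup P')$ for every context $H$ and both values of $\alpha$. A piece is *reducible* if it is equivalent to a piece with fewer edges.

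For a nonempty connected vertex set $S$ of $G$, let $G\langle S\rangle$ be the piece formed by all edges incident to $S$. Its boundary consists of the neighbors of $S$ outside $S$. We call such a piece a *bridge* with *interior* $S$.

A bridge is *$b$-planar* if it arises from a planar bridge with at most $b$ boundary vertices by identifying some of those boundary vertices (possibly none). By (F2), every $b$-planar bridge $P$ and every context $H$ satisfy
$$\kappa(H\cup P)\le \mathrm{eg}(H)+2b+1. \tag{1}$$

Now let $G$ be simple. A *patch* $(U,T)$ of $G$ consists of a graph $U$ drawn in the sphere, a set $T$ of *terminal* vertices of $U$, and a homomorphism $\pi:U\to G$ that is injective on edges. For each non-terminal $v$, every edge of $G$ at $\pi(v)$ must be the image of an edge at $v$.

Thus $U$ is simple, and we may regard its non-terminals as vertices of $G$. If $S$ is a component of $U-T$, then $G\langle S\rangle$ is $|T|$-planar. A patch is *reduced* if $G\langle S\rangle$ is irreducible for every connected set $S$ of non-terminals.

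## 3 Counting Schemes

We begin with the exact algorithm. A *labelling* declares one flag of each end to be its *in-flag* and the other its *out-flag*. A scheme is *consistent* with the labelling if each corner joins an out-flag to an in-flag. Every scheme is consistent with one of the $2^{2m}$ labellings.

Fix a labelling. In a proper $2$-coloring of the flags of a consistent scheme, the in-flags at each vertex get one color and the out-flags get the other. Hence orientability depends only on the labelling, and it can be tested in polynomial time.

Consider the permutations $\rho$ of the $2m$ ends that keep each end at its own vertex. Such a permutation defines corners, joining the out-flag of $h$ to the in-flag of $\rho(h)$, and hence it defines faces. It is a scheme exactly when it has one cycle per vertex.

Choose one *root* end at each vertex. The next lemma is a form of the determinant–permanent identity for Hamiltonian cycles [9].

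**Lemma 3.1.** *Let $A$ range over the sets of non-root ends with $\rho(A)=A$. The sum $\sum_A(-1)^{|A|}\operatorname{sgn}(\rho|_A)$ is $1$ if $\rho$ is a scheme and $0$ otherwise.*

*Proof.* The sets $A$ are the unions of root-free cycles of $\rho$. A union of $k$ cycles contributes $(-1)^k$. So the sum is $1$ if there is no root-free cycle, and $0$ otherwise. ∎

To count the consistent schemes with $f$ faces, it now suffices to compute, for each root-free $A$, the sum of $\operatorname{sgn}(\rho|_A)$ over all $\rho$ with $f$ faces and $\rho(A)=A$. We use dynamic programming over subsets in the manner of Held and Karp [10].

Order the flags and the ends arbitrarily, and generate $\rho$ face by face. To start a face, let $x$ be the least flag not yet in a corner, and let $y$ be the other flag of its side. Then choose a corner $yz$, where $z$ satisfies three conditions:

- $z$ is at the same vertex as $y$ and is not yet in a corner;
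- one of $y,z$ is an in-flag and the other is an out-flag;
- the ends containing $y$ and $z$ are both in $A$ or both outside $A$.

If $z=x$, the face is complete. Otherwise replace $y$ by the other flag of the side of $z$, and continue. Every $\rho$ with $\rho(A)=A$ is generated by exactly one sequence of choices.

A choice sets $\rho(h)=h'$ for some $h$ and $h'$. If $h,h'\in A$, give it weight $(-1)^{a+a'}$. Here $a$ counts the ends in $A$ greater than $h$ whose out-flag is already in a corner, and $a'$ counts the ends in $A$ greater than $h'$ whose in-flag is already in a corner. All other choices have weight $1$.

The product of the weights is the sign of the order in which the arguments of $\rho|_A$ were listed, times the sign of the order in which their images were listed. This product is $\operatorname{sgn}(\rho|_A)$.

The available choices and their weights depend only on $x$, $y$, and the set of flags already in corners. We take these, together with the number of completed faces, as the state. There are $2^{4m}m^{O(1)}$ states, and all sums have $O(m\log m)$ bits. Trying all labellings and all sets $A$ tells us which numbers of faces occur among orientable schemes and among non-orientable schemes.

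**Theorem 3.2.** *The Euler genus, orientable genus, and non-orientable genus of a graph with $m$ edges can be computed deterministically in $2^{8m}m^{O(1)}$ time.*

## 4 Reducible Bridges

We give three sufficient conditions for a bridge to be reducible. None involves the genus of the context.

**Lemma 4.1.** *Let $S$ be a connected set of non-terminals in a patch $(U,T)$. Suppose that $S$ has at most one neighbor in $U$, or that it has exactly two neighbors $u,v$ and $U$ contains a $u,v$-path avoiding $S$. Then $G\langle S\rangle$ is reducible.*

*Proof.* In the second case $U\langle S\rangle+uv$ is planar. If $\pi(u)\ne\pi(v)$, the bridge contains a path between its boundary vertices and can be drawn in a thin neighborhood of an edge between them. It is therefore equivalent to that edge.

In all remaining cases the bridge is planar and has at most one boundary vertex, so it is equivalent to the edgeless piece. ∎

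### 4.1 Bridges with few boundary vertices

Let $P$ be a $b$-planar bridge with interior $S$, let $H$ be a context, and let $R$ be a scheme of $H\cup P$. At a vertex incident to edges of both $P$ and $H$, the cyclic order of ends splits into maximal *$P$-runs* and *$H$-runs*. Let $t(R)$ be the total number of $H$-runs at such vertices, which equals the number of $P$-runs.

When some corners are removed from a scheme, their flags become *free*. A *chain* is an alternating path of ends and corners between two free flags. A *segment* is an alternating path of sides and corners between two free flags.

**Lemma 4.2.** *Some optimal scheme $R$ of $H\cup P$ has $t(R)\le\tau(b):=3\binom b2+17b+4$.*

*Proof.* Start with any optimal $R$. Each $P$-run lies in a corner of $R|H$, which we call *marked*. Removing the marked corners from $R|H$ leaves $t(R)$ chains, namely the $H$-runs, and $t(R)$ segments.

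Suppose a segment joins the two free flags of one $H$-run, and the same vertex has another $H$-run. In $R$, move the first run next to the second, keeping its direction around the vertex. This cuts the segment out of one place on a face and splices it into another. The number of faces and the orientability are unchanged, while $t(R)$ decreases. Repeat this move as long as possible. Afterwards at most $b$ segments join the two free flags of a single run.

Let $F$ be the number of faces of $R|H$ that contain a marked corner. We may assume $F\ge1$. Add to $H$ a spanning tree of $S$ and, for each of these $F$ faces, one edge of $P$ entering it. Each of the $F$ edges merges a new face with the face containing the tree. Thus $\chi$ falls by $2F-2$, while the number of components falls by at most $b-1$. By (F1) and (1),
$$\mathrm{eg}(R|H)+2F-2b\ \le\ \mathrm{eg}(R)\ \le\ \mathrm{eg}(H)+2b+1. \tag{2}$$

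We now build another scheme of $H$ by pairing the free flags differently. Call a new corner *allowed* if it joins two different current chains at the same vertex. Apply the following steps while possible.

1. If an unused segment has both free flags at one vertex and the corner between them is allowed, add that corner.
2. If four unused segments join the same two distinct vertices, join two of them by allowed corners at both vertices. This is possible because each free flag of the first segment excludes at most one of the other three segments.

Each step closes one face, uses at most two segments, and adds at most two corners. Suppose we stop after $k$ steps. At most $3\binom b2$ unused segments join distinct vertices. Every other unused segment joins the two free flags of one chain. At most $b$ of those chains are original runs, and at most $2k$ contain a new corner. Hence
$$t(R)\le 4k+3\tbinom b2+b.$$

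Join the remaining chains at each vertex into a single cycle. The result is a scheme of $H$ that has all unmarked faces of $R|H$ and at least $k$ more. So $\mathrm{eg}(H)\le\mathrm{eg}(R|H)+F-k$. With (2), this gives $k\le4b+1$. ∎

**Lemma 4.3.** *There is a function $\phi$ such that every $b$-planar bridge with more than $\phi(b)$ edges is reducible.*

*Proof.* A *partial scheme* $Q$ of $P$ is a set of disjoint corners that forms one cycle at each interior vertex and only chains at the boundary vertices. The graph on the flags of $P$ formed by the ends, the sides, and these corners is connected. The *profile* of $Q$ records the following data, up to renaming the free flags:

- the boundary vertex of each free flag;
- the pairings of the free flags by chains and by segments;
- whether the flag graph is bipartite and, if so, the induced partition of the free flags;
- the integer $x(Q)=|S|-|E(P)|+(\text{number of closed faces of }Q)$.

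Take $R$ from Lemma 4.2. Remove every corner between a flag of $P$ and a flag of $H$, and remove one corner at each boundary vertex with no edge of $H$. On $P$ this leaves a partial scheme $Q$ with at most $\tau(b)+b$ chains.

Let $b'$ be the number of boundary vertices with no edge of $H$, let $F$ be as above, and let $F'$ be the number of faces of $R$ through a removed corner. Then
$$\chi(R)-\chi(R|H)=x(Q)+b'+F'-F.$$
The numbers $b'$, $F$, and $F'$ are bounded in terms of $b$. So is the left side, because $0\le\mathrm{eg}(R)-\mathrm{eg}(R|H)\le2b+1$ and the numbers of components differ by at most $b+1$. Thus $|x(Q)|\le\xi(b)$ for a function $\xi$ independent of $P$ and $H$.

The *type* of $P$ is the set of profiles of its partial schemes that have at most $\tau(b)+b$ chains and satisfy $|x(Q)|\le\xi(b)$. For a given boundary there are finitely many types.

Let $P'$ be a $b$-planar bridge with the same boundary and type as $P$. Replace $Q$ by a partial scheme of $P'$ with the same profile, and restore the removed corners. We obtain a scheme of $H\cup P'$ with the same $\chi$ and the same orientability as $R$. The number of components is also the same, since both bridges are connected. Hence $\kappa(H\cup P')\le\kappa(H\cup P)$, and by symmetry $P$ and $P'$ are equivalent.

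Choose a smallest $b$-planar bridge of each type, and let $\phi(b)$ be the largest number of edges among them. ∎

### 4.2 Bridges with nested cycles

A *$q$-nest* in a patch is a sequence of disjoint cycles $C_0,\dots,C_q$ that bound closed discs $\Delta_0\subset\dots\subset\Delta_q$, where $\Delta_q$ contains no terminal.

**Lemma 4.4.** *A reduced patch $(U,T)$ with $b$ terminals has no $10J$-nest with $J>1+\log_{35/34}(2b+3)$.*

*Proof.* Suppose it has one. We show that an edge $e$ of $C_0$ can be deleted in every context.

*The disc is rigid.* Let $W$ be the part of $U$ in the outermost disc $\Delta_{10J}$, and let $X$ be a set of at most two vertices of $W$. We claim that every component of $W-X$ meets $C_{10J}$. A component that does not has all its neighbors in $X$. For $|X|\le1$ this contradicts Lemma 4.1, so $W$ is $2$-connected. For $|X|=2$, $2$-connectivity gives a path between the two vertices of $X$ that avoids the component, and Lemma 4.1 applies again.

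Add a vertex outside the disc adjacent to all of $C_{10J}$. By the claim, the result $W^+$ is a $3$-connected simple plane graph. Its face boundaries are therefore induced cycles, and any two of them meet in at most a vertex or an edge.

Let $S$ be the component of $U-T$ containing $W$, and let $P=G\langle S\rangle$. Fix a context $H$ and put $K=H\cup P$. Let $R$ be an optimal scheme of $K-e$. It suffices to prove $\kappa(K)\le\kappa(R)$, since then $P-e$ is equivalent to $P$ and the patch is not reduced.

Extend $R$ to a scheme $R^+$ of $K$ with $\mathrm{eg}(R^+)\le\mathrm{eg}(R)+2$. A face of $W^+$ inside the disc is *good* if its boundary cycle bounds a face of $R^+$. A vertex in the open disc is *good* if all its faces are good. The other faces and vertices there are *bad*.

We measure distances in the *radial graph* of $W^+$, which joins each vertex to its incident faces. For $1\le j\le J$, let $A_j$ be the open annulus between $C_{10j-10}$ and $C_{10j}$, and let $M_j=C_{10j-5}$. Every radial path of length less than $10$ that starts at a vertex of $M_j$ stays in $A_j$.

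*Bad faces carry genus.* Let $z$ be a face incident to a vertex of $M_j$, and let $Z$ be its boundary. Let $N(z)$ be the union of the boundaries of all faces that meet $Z$. It contains every edge of $K$ incident to $Z$, and its vertices are within distance $3$ of $z$.

Removing $V(Z)$ from the boundary of any other face that meets $Z$ leaves a path, and consecutive such paths around $Z$ share a vertex. So $N(z)-V(Z)$ is connected. If $\mathrm{eg}(R^+|N(z))=0$, then by the Jordan curve theorem all edges leaving $Z$ lie on one side of it, and $z$ is good. Thus $\mathrm{eg}(R^+|N(z))\ge1$ whenever $z$ is bad.

Let $\mathcal Z_j$ be a maximal set of bad faces incident to $M_j$ with pairwise distances greater than $6$. Put $p_j=|\mathcal Z_j|$ and $\sigma_j=p_1+\dots+p_j$. The graphs $N(z)$ with $z\in\mathcal Z_j$ lie in $A_j$. Over all $j$, they are vertex-disjoint from one another and from $H$. By (F1) and (1),
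$$\mathrm{eg}(H)+\sigma_J\le\mathrm{eg}(R^+)\le\mathrm{eg}(H)+2b+3. \tag{3}$$

*A separating curve with few bad vertices.* Call a closed walk in $A_j$ *odd* if it winds around the annulus an odd number of times. Start with the odd radial walk that follows $M_j$, replacing each edge by the face on its inner side.

For $z\in\mathcal Z_j$, let $D_z$ be the set of bad vertices of $M_j$ within distance $7$ of $z$, and fix a shortest radial path from $z$ to each of them. By the maximality of $\mathcal Z_j$, every bad vertex of $M_j$ lies in some $D_z$.

Process the faces $z\in\mathcal Z_j$ in turn. If the current walk visits $D_z$, cut it at all such visits and close each subwalk by the two fixed paths to $z$. These closed walks sum to the current walk modulo $2$, so one of them is odd. Keep that one. It meets $D_z$ only on the two added paths, which contain at most $8$ vertices of $W$.

The final walk is odd and contains at most $8p_j$ bad vertices. It contains a simple odd cycle $\gamma$ of the radial graph. This curve lies in $A_j$ and separates its two boundary cycles. Let $s\le8p_j$ be the number of bad vertices on $\gamma$.

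*Redrawing the inside.* Let $I$ be the subgraph formed by the edges of $W$ inside $\gamma$, and let $O$ be formed by all other edges of $K$. They share exactly the vertices of $\gamma$. Since $e\in I$, we have $R^+|O=R|O$.

At a good vertex of $\gamma$, the good faces supply all the corners of $R^+$. So the edges of $I$ are consecutive there, and deleting them creates one new corner of $R|O$. Two good vertices that are consecutive on $\gamma$ are joined through a good face. The part of that face outside $\gamma$ links their new corners along the boundary of the ribbon surface of $R|O$.

If $s=0$, these links form a whole boundary circle. We cap it with the disc bounded by $\gamma$, which contains $I$. This embeds $K$ at cost at most $\kappa(R|O)\le\kappa(R)$.

If $s>0$, the good vertices form at most $s$ maximal consecutive sequences on $\gamma$. These determine pairwise disjoint boundary arcs of the ribbon surface. Glue the corresponding arcs of the disc to them. The two copies of each good vertex can then be merged within the surface. Finally, identify the two copies of each bad vertex. By (F2), this embeds $K$ at cost at most $\mathrm{eg}(R|O)+4s+1$.

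*Counting.* Suppose none of these $J$ embeddings has cost at most $\kappa(R)$. Then for every $j$, with $O$ the subgraph defined for that $j$,
$$p_j\ge1\qquad\text{and}\qquad\mathrm{eg}(R)\le\mathrm{eg}(R|O)+32p_j.$$
The graphs $N(z)$ from $A_1,\dots,A_{j-1}$ are vertex-disjoint from $O$, so (F1) gives $\mathrm{eg}(R|O)+\sigma_{j-1}\le\mathrm{eg}(R)+2$. Therefore $\sigma_{j-1}\le32p_j+2\le34p_j$, and so $\sigma_J\ge(35/34)^{J-1}>2b+3$. This contradicts (3). ∎

**Corollary 4.5.** *A reduced patch with $b\ge2$ terminals has treewidth $O(\sqrt b\log b)$.*

*Proof.* By Lemma 4.4, the patch has no $q$-nest for some $q=O(\log b)$. Suppose $U$ has a grid minor with side length $\lceil\sqrt{b+1}\,\rceil(2q+2)+2$. Its interior contains $b+1$ disjoint subgrids, each with $q+1$ concentric cycles. The grid has a unique embedding in the sphere, so these give $b+1$ families of nested cycles of $U$ whose outermost discs are disjoint. One of these discs contains no terminal, a contradiction. The bound now follows from the grid theorem. ∎

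## 5 Shrinking the Graph

### 5.1 The size of a reduced patch

The following recursion is of the kind used for protrusion decompositions in [7].

**Lemma 5.1.** *There is an absolute constant $L$ such that every reduced patch with $b$ terminals has at most $Lb$ edges.*

*Proof.* We first bound the number of edges by some function of $b$. By Lemma 4.1, every component of $U-T$ has at least two neighbors, and each pair of terminals is the whole neighborhood of at most one component. By planarity, any three terminals are all adjacent to at most two common components. So there are $O(b^3)$ components.

Each component is incident to at most $\phi(b)$ edges by Lemma 4.3, and at most $\binom b2$ edges join two terminals. This gives the desired function of $b$. The same argument shows that a reduced patch with $b\le1$ has no edges.

We now prove the bound $L(b-b^{3/4})$ by induction. Fix a large constant $b_0$, and choose $L$ so that the bound holds for $b\le b_0$.

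Let $b>b_0$. By Corollary 4.5, $U$ has treewidth less than $b^{2/3}-1$. So $U$ is the union of edge-disjoint subgraphs $U_1$ and $U_2$ that share a set $X$ of at most $b^{2/3}$ vertices, where each $U_i$ has at most $2b/3$ terminals outside $X$. Declare the vertices of $X$ to be terminals in both. We obtain two reduced patches, with $b_1$ and $b_2$ terminals, such that
$$b_i\le 3b/4,\qquad b\le b_1+b_2\le b+2b^{2/3}.$$
Then $b_1^{3/4}+b_2^{3/4}\ge(b_1+b_2)(3b/4)^{-1/4}\ge1.07\,b^{3/4}$. By induction, $U$ has at most $L(b+2b^{2/3}-1.07\,b^{3/4})$ edges. This is at most $L(b-b^{3/4})$ when $b_0$ is large enough. ∎

**Lemma 5.2.** *There are absolute constants $r$ and $\lambda$ with the following property. Every simple graph $G$ with $m\ge\lambda\,\mathrm{eg}(G)$ edges contains at least $m/(2r)$ edge-disjoint reducible bridges, each with at most $r$ edges.*

*Proof.* Embed $G$ with Euler genus $g=\mathrm{eg}(G)$. Expand each vertex into a path with one vertex per incident edge, following the cyclic order. The result has $2m$ vertices and maximum degree at most $3$, and it lies in the same surface. By the planarization theorem, deleting $O(\sqrt{gm})$ of its edges makes it planar.

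Delete these edges and contract the surviving path edges. Restore each deleted edge of $G$ as an isolated edge with two new endpoints. We obtain a planar graph $U$ with a homomorphism to $G$ that is bijective on edges.

Call a vertex of $G$ *affected* if an edge of its path or one of its incident edges was deleted. Let $T$ consist of all preimages of affected vertices. Each deleted edge accounts for at most four of these, so $(U,T)$ is a patch with $|T|=O(\sqrt{gm})$.

Divide $U$ into regions of at most $r$ edges. Each region is a patch, whose terminals are its vertices in $T$ and the vertices it shares with other regions. The regions have $O(\sqrt{gm}+m/\sqrt r)$ terminals in total. By Lemma 5.1, the reduced regions together contain $O(m/\sqrt\lambda+m/\sqrt r)$ edges, with an absolute hidden constant.

Choose $r$ and $\lambda$ so that this is at most $m/2$. Then at least $m/(2r)$ regions are not reduced, and each of them contains a reducible bridge. ∎

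### 5.2 The algorithm

Up to isomorphism, there are finitely many bridges with at most $r$ edges. The algorithm stores a fixed table that gives a smaller equivalent piece for each reducible one. It needs neither an embedding nor the value of $g$. It repeats the following round.

1. Use radix sort to remove loops, duplicate edges, and isolated vertices, and renumber the vertices. Let $m'$ be the number of remaining edges. Stop if $m'=0$.
2. List all connected vertex sets that are incident to at most $r$ edges. Among their bridges, greedily select a maximal edge-disjoint family of reducible ones.
3. If the family has fewer than $m'/(2r^2)$ members, stop. Otherwise replace every member by its entry in the table.

The interior of a selected bridge is disjoint from every other selected bridge. Hence the replacements do not interfere, and each preserves $\kappa$ for both values of $\alpha$.

Every set listed in step 2 has at most $r+1$ vertices, all of degree at most $r$. Each vertex therefore lies in $O(1)$ such sets, and they can be found in constant time per vertex. So a round takes time linear in the size of its input graph. A round that does not stop removes at least $m'/(2r^2)$ edges, and so the total time is $O(n+m)$.

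Suppose $m'>0$ and $m'\ge\lambda g$. Each bridge given by Lemma 5.2 shares an edge with a member of the maximal family, and each member shares edges with at most $r$ of them. The family then has at least $m'/(2r^2)$ members, so the algorithm does not stop. This proves the following.

**Theorem 5.3.** *Given a graph of Euler genus $g$, we can compute deterministically in $O(n+m)$ time a graph with $O(g)$ edges that has the same Euler genus and the same non-orientable genus. The hidden constants are absolute.*

Applying Theorem 3.2 to this graph gives our main result.

**Theorem 5.4.** *The Euler genus $g$ and the non-orientable genus of a graph with $n$ vertices and $m$ edges can be computed deterministically in $2^{O(g)}+O(n+m)$ time.*
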